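\documentclass[12pt,a4paper]{amsart}

\usepackage{enumerate}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=20mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title{Density functions for generic ideals and Fr\"oberg's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the density function of the ideals generated by $r$ generic forms of degree $n$ in $d$ variables. For all fixed $d$ and $r$, and in every characteristic, we prove that Fr\"oberg's conjecture gives the exact Hilbert function in all degrees outside an interval of length $O(\sqrt{n\log n})$ around the predicted socle degree. All Koszul homology modules are determined to the same precision. We extend the density formula to standard graded domains and deduce the optimal lower bound for the Hilbert-Kunz multiplicity of an equigenerated ideal in terms of its multiplicity and number of generators. We also prove the conjecture of Das and Truong on saturation density functions.
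\end{abstract}

\maketitle

\section{Introduction}

A density function records the limiting shape of the Hilbert functions of a sequence of graded ideals. Trivedi \cite{Tri18} introduced such functions for Frobenius powers. Das, Roy and Trivedi \cite{DRT25} studied them for Noetherian filtrations and their saturations, and Das and Truong \cite{DT26} proved that they exist for arbitrary filtrations. In each case, existence comes from multiplicative relations between the ideals. This article treats a basic sequence with no such relations: the ideals generated by a fixed number of generic forms of growing degree. By semicontinuity, its density function bounds the behavior of all equigenerated ideals with that number of generators.

Let $S$ be a polynomial ring in $d$ variables over a field, and let $I_n\subseteq S$ be generated by $r$ generic forms of degree $n$. The Hilbert function of $S/I_n$ is the subject of the equigenerated case of a conjecture from 1985.

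\begin{conjecture}[Fr\"oberg \cite{Fro85}]\label{froberg}
The Hilbert series of $S/I_n$ is obtained from $(1-T^n)^r/(1-T)^d$ by deleting all terms from the first nonpositive coefficient onwards.
\end{conjecture}

The conjecture is clear for $r\leq d$. It holds for $d\leq 2$ by Fr\"oberg \cite{Fro85}, for $d=3$ by Anick \cite{Ani86}, and for $r=d+1$ in characteristic zero by Stanley \cite{Sta80}. Hochster and Laksov \cite{HL87} proved it in degree $n+1$. Further ranges of degrees are treated in \cite{Aub95}, \cite{MM03} and \cite{BDL26}, and Nenashev \cite{Nen17} settled many cases in which $r$ is large in terms of $n$. One can also specialize to powers of linear forms and use results on fat points, but these powers do not have the predicted Hilbert function for every $r$; see \cite{Iar97}. To our knowledge, for arbitrary fixed $d$ and $r$, even the leading terms in $n$ of the length and socle degree of $S/I_n$ were unknown.

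\subsection*{Fr\"oberg's conjecture outside a short interval}
Write $y_+=\max\{y,0\}$ and set
\begin{equation}\label{spline}
P_{d,r}(x)=\frac{1}{(d-1)!}\sum_{j=0}^r(-1)^j\binom{r}{j}(x-j)_+^{d-1}.
\end{equation}
Assume that $2\leq d<r$, and let $\tau$ be the least positive zero of $P_{d,r}$. Our main result, Theorem \ref{mainthm}, provides a constant $C=C(d,r)$ such that, for $n\gg0$,
\[
\dim (S/I_n)_m=
\begin{cases}
\displaystyle\sum_{0\leq j\leq m/n}(-1)^j\binom{r}{j}\binom{m-jn+d-1}{d-1}&\text{if } m\leq\tau n-C\sqrt{n\log n},\\[3ex]
0&\text{if } m\geq\tau n+C\sqrt{n\log n}.
\end{cases}
\]
These are exactly the values in Conjecture \ref{froberg}, and the characteristic is arbitrary. In particular, the socle degree of $S/I_n$ is asymptotic to $\tau n$. For six forms in four variables, for instance, $\tau\approx 2.24$ is a root of $5x^3-36x^2+81x-57$.

We do not prove the whole conjecture. The remaining $O(\sqrt{n\log n})$ degrees are determined only approximately. For forms of different degrees, we treat only one additional generator (Corollary \ref{extra}).

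\subsection*{Koszul homology and expanding modules}
The proof is an induction on $d$ and $r$ that involves all the Koszul homology modules $H_0=S/I_n,H_1,\ldots,H_{r-d}$. The zeros of $P_{d,r}$ divide $[0,r]$ into $r-d+1$ intervals. We show that, after rescaling by $n$, these are asymptotically the supports of the successive modules $H_j$.

The induction also carries a growth condition on all submodules of $H_j$, which we call \emph{expansion}. It is a linear version of the normalized matching property of ranked posets. We lift it from a hyperplane section (Proposition \ref{lifting}) by the argument behind the product theorem of Harper \cite{Har74} and Hsieh and Kleitman \cite{HK73}.

The main new tool is Theorem \ref{key}. If $f$ is a generic form of degree $a$ and $M$ is a graded module, then the kernel of $f$ on $M$ lies in a submodule $W$ satisfying
\[
\mm^{a+d-1}W\subseteq fW.
\]
In an expanding module this forces exponential growth of $W$ wherever the Hilbert function predicts injectivity with a sufficient margin. The kernel must therefore vanish there. The module $W$ plays the role of a shrunk subspace in the theory of noncommutative rank \cite{FR04,IKQS15}. We construct it by differentiating in the parameters, an idea familiar from \cite{EKL95}.

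\subsection*{Graded domains and Hilbert-Kunz multiplicities}
Theorem \ref{domain} shows that the density function of general equigenerated ideals in a standard graded domain $R$ depends only on $d=\dim R$, $r$, and the multiplicity $e(R)$. In positive characteristic, it follows that every $\mm_R$-primary ideal $I$ generated by $r$ forms of one degree satisfies
\[
e_{HK}(I)\geq P_{d+1,r}(\tau)\,e(I).
\]
Here the degree need not be large, and the constant is optimal for every $R$ (Corollary \ref{HK}). This refines the bound $e_{HK}(I)\geq e(I)/d!$. For the maximal ideal of a hypersurface, the bound goes back to Buchweitz and Chen \cite{BC97}.

\subsection*{Saturated filtrations}
Das and Truong conjectured that the density function of a saturated filtration is continuous, and continuously differentiable outside a finite set \cite[Conjecture 1.1]{DT26}. They proved this for polynomial rings, for saturations of Noetherian filtrations, and in dimension two. A simpler use of hyperplane sections gives the general case (Theorem \ref{sat}).

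Section \ref{prelim} contains the facts we need about splines and log-concave sequences. Section \ref{expanding} develops expanding modules, and Section \ref{koszul} proves the main theorem. Section \ref{domains} treats graded domains and Hilbert-Kunz multiplicities. Section \ref{saturated}, which is independent of the others, deals with saturated filtrations.

\section{Splines and log-concave sequences}\label{prelim}

Let $1\leq d\leq r$. For $d=1$ we interpret $y_+^0$ in \eqref{spline} as the indicator of $y\geq0$. Thus $P_{1,r}=(-1)^j\binom{r-1}{j}$ on $[j,j+1)$. An $r$-th difference kills polynomials of degree $d-1$, so $P_{d,r}$ vanishes outside $[0,r]$. For $d\geq2$ we have
\begin{equation}\label{identities}
\begin{gathered}
P_{d,r}(x)=\int_0^xP_{d-1,r}(y)\,dy,\qquad P_{d,r}(r-x)=(-1)^{r-d}P_{d,r}(x),\\
P_{d,r}(x)=P_{d,r-1}(x)-P_{d,r-1}(x-1).
\end{gathered}
\end{equation}
The \emph{nodes} of $P_{d,r}$ are its zeros in $[0,r]$ if $d\geq2$, and the integers $0,\ldots,r$ if $d=1$. The functions $P_{d,r}$ are derivatives of the cardinal B-spline $P_{r,r}$, and the next lemma is classical.

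\begin{lemma}\label{nodes}
The function $P_{d,r}$ has exactly $r-d+2$ nodes $0=z_0<\cdots<z_{r-d+1}=r$, and it has sign $(-1)^j$ on $(z_j,z_{j+1})$. For $d\geq2$ the following also hold.
\begin{enumerate}[$(i)$]
\item If $\bar z_j$ are the nodes of $P_{d-1,r}$, then $\bar z_j<z_j<\bar z_{j+1}$ for $1\leq j\leq r-d$. In particular, these zeros $z_j$ are simple.
\item If $r>d$ and $z'_j$ are the nodes of $P_{d,r-1}$, then $z'_j+1<z_{j+1}<z'_{j+1}$ for $0\leq j<r-d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $r$, and let $N_d$ be the number of nodes of $P_{d,r}$. This function is strictly monotone on each closed interval between consecutive nodes of $P_{d-1,r}$. Hence $N_d\leq N_{d-1}-1$. Since $N_1=r+1$ and $N_r\geq2$, equality holds at every step. So each of these intervals contains exactly one zero, and no zero belongs to two of them. This gives the number of nodes, the signs, and $(i)$.

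We prove $(ii)$ by induction on $r$, together with the assertion that consecutive nodes differ by more than $1$. For $r=d$ the nodes are $0$ and $d\geq2$. Let $r>d$. By \eqref{identities} and the induction hypothesis, $P_{d,r}$ has sign $(-1)^j$ at $z'_j+1$ and sign $(-1)^{j+1}$ at $z'_{j+1}$. It therefore vanishes between these points. This accounts for all $r-d$ interior zeros and proves $(ii)$, from which the assertion on spacing follows.
\end{proof}

A \emph{weight} on an interval of integers is a positive sequence $w$ on that interval with $w(t)^2\geq w(t-1)w(t+1)$. We extend it by zero outside the interval. It is well known that the convolution of two weights, one of finite support, is a weight. We also need the discrete form of a theorem of Efron \cite{Efr65}.

\begin{lemma}[Efron]\label{efron}
Let $u,v$ be weights on intervals $X,Y\subseteq\ZZ$, with $X$ finite. If $\phi\colon X\times Y\to\mathbb R$ is nondecreasing in each variable, then
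\[
t\longmapsto\frac{\sum_{s+e=t}u(s)v(e)\phi(s,e)}{\sum_{s+e=t}u(s)v(e)}
\]
is nondecreasing on $X+Y$.
\end{lemma}

\begin{proof}
Let $\xi_t$ be a random integer whose law is proportional to $u(s)v(t-s)$. For $s<s'$, log-concavity gives $v(t-s')v(t+1-s)\leq v(t-s)v(t+1-s')$. Hence $\xi_{t+1}$ stochastically dominates $\xi_t$. Exchanging $u$ and $v$ shows that $\xi_t+1$ stochastically dominates $\xi_{t+1}$. Realize the variables by their quantile functions, so that $\xi_t\leq\xi_{t+1}\leq\xi_t+1$. Then $\phi(\xi_t,t-\xi_t)\leq\phi(\xi_{t+1},t+1-\xi_{t+1})$, and we take expectations.
\end{proof}

\section{Expanding modules over a polynomial ring}\label{expanding}

\subsection{Setup}
Let $F$ be any field, $S=F[x_1,\ldots,x_d]$, and $\mm=(x_1,\ldots,x_d)$. In this section modules are graded and of finite length, and submodules are graded. For a field extension $L/F$ we put $M_L=M\otimes_FL$. Dimensions of submodules of $M_L$ are taken over $L$.

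\begin{definition}
Let $w$ be a weight on $[\alpha,\beta]$. A module $M$ is \emph{expanding with weight $w$} if $M_t=0$ for $t<\alpha$ and, for every extension $L/F$ and every submodule $U\subseteq M_L$, the sequence
\[
\frac{\dim U_t}{w(t)},\qquad \alpha\leq t\leq\beta,
\]
is nondecreasing.
\end{definition}

Nothing is required in degrees above $\beta$. For the rest of this section, $d\geq2$.

\subsection{Lifting from a hyperplane}

\begin{proposition}\label{lifting}
Let $A$ and $B$ be expanding $S/(x_d)$-modules, with weights $u$ on $[\alpha_A,\beta_A]$ and $v$ on $[\alpha_B,\beta_B]$. Let $M$ be an $S$-module with degree-preserving homomorphisms
\[
M/x_dM\hookrightarrow A\qquad\text{and}\qquad B\twoheadrightarrow(0:_Mx_d).
\]
Let $\alpha,b,\beta$ be integers with $\alpha_A\leq\alpha\leq b\leq\beta_A$ and $b\leq\alpha_B\leq\beta\leq\beta_B$. Suppose that $M_t=0$ for $t<\alpha$, and that the second map is bijective in degrees at most $\beta$. Put
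\[
w_1(t)=\sum_{s=\alpha}^tu(s),\qquad w_2(t)=\sum_{s=t}^{\beta}v(s).
\]
Then $M$ is expanding with the weight
\[
w(t)=\begin{cases}w_1(t)&\text{if }\alpha\leq t\leq b,\\ w_1(b)\,w_2(t)/w_2(b)&\text{if }b\leq t\leq\beta.\end{cases}
\]
\end{proposition}

\begin{proof}
The sequences $w_1$ and $w_2$ are convolutions of $u|_{[\alpha,b]}$ and $v|_{[\alpha_B,\beta]}$ with the constant weights on $\ZZ_{\geq0}$ and $\ZZ_{\leq0}$, respectively. So they are log-concave. As $w_1$ is increasing and $w_2$ is nonincreasing, $w$ is log-concave at $b$ too.

The hypotheses survive field extension, so it is enough to consider a submodule $U\subseteq M$.

\emph{Step 1: degrees $\alpha\leq t\leq b$.} For $e\geq0$, let $V^{(e)}\subseteq A$ be the image of $(U:_Mx_d^e)$. These submodules increase with $e$. Since $B$ vanishes below degree $\alpha_B$, multiplication by $x_d$ is injective on $M_s$ for $s<b$. Consequently, multiplication by $x_d^e$ induces an isomorphism
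\[
V^{(e)}_{t-e}\cong (U\cap x_d^eM)_t/(U\cap x_d^{e+1}M)_t.
\]
Summing over $e$ gives
\[
\dim U_t=\sum_{s=\alpha}^t\dim V^{(t-s)}_s.
\]
The function $\phi(s,e)=\dim V_s^{(e)}/u(s)$ on $[\alpha,b]\times\ZZ_{\geq0}$ is nondecreasing in each variable, because $A$ is expanding. By Lemma \ref{efron}, $\dim U_t/w_1(t)$ is nondecreasing on $[\alpha,b]$.

\emph{Step 2: degrees $b\leq t\leq\beta$.} For $e\geq0$, let $N^{(e)}\subseteq B$ be the preimage of $x_d^eU\cap(0:_Mx_d)$. These submodules decrease with $e$. If $t+e\leq\beta$, then
\[
\dim x_d^eU_t-\dim x_d^{e+1}U_t=\dim N^{(e)}_{t+e}.
\]
Therefore
\begin{equation}\label{falling}
\frac{\dim U_t}{w_2(t)}=\frac{1}{w_2(t)}\sum_{s=t}^{\beta}\dim N_s^{(s-t)}+\frac{\dim x_d^{\beta+1-t}U_t}{w_2(t)}.
\end{equation}
The function $\phi(s,e)=\dim N_s^{(-e)}/v(s)$ on $[\alpha_B,\beta]\times\ZZ_{\leq0}$ is nondecreasing in each variable. Lemma \ref{efron} shows that the first term on the right of \eqref{falling} is nondecreasing in $t$. So is the second, since $x_dU_t\subseteq U_{t+1}$ and $w_2$ is nonincreasing.
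\end{proof}

\subsection{Multiplication by a generic form}
Fix $a\geq1$. Take an indeterminate $y_g$ for each monomial $g$ of degree $a$, and set
\[
L=F(y_g\mid\deg g=a),\qquad f=\sum_gy_g\,g\in S_L,\qquad c=d-1.
\]

\begin{theorem}\label{key}
For every $S$-module $M$ there is a submodule $W\subseteq M_L$ such that
\[
(0:_{M_L}f)\subseteq W\qquad\text{and}\qquad\mm^{a+c}W\subseteq fW.
\]
\end{theorem}

\begin{proof}
Put $Z=(0:_{M_L}f)$. Let $D_g^{[j]}$ be the $j$-th Hasse derivative on $L$ with respect to $y_g$; it extracts the coefficient of $T^j$ after the substitution $y_g\mapsto y_g+T$. It acts on $M_L$ through the factor $L$. These operators are $S$-linear, preserve degrees, and commute with each other. The Leibniz rule gives
\begin{equation}\label{leibniz}
D_g^{[j+1]}(fv)=fD_g^{[j+1]}v+gD_g^{[j]}v\qquad(v\in M_L).
\end{equation}
Let $W^{(j)}$ be the $S_L$-submodule generated by the sets $\mm^{ci}D_g^{[i]}Z$, for all $g$ and $0\leq i\leq j$. Put $W^{(-1)}=0$ and $W=\bigcup_jW^{(j)}$. Then $W$ is graded and contains $W^{(0)}=Z$.

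\emph{Step 1: changing the direction of differentiation.} Let $g,g'$ be monomials of degree $a$ with $x_lg=x_ig'$, where $i\neq l$. For $h\in S$, consider the operator
\[
E_g(h)=\sum_{j\geq0}T^jh^jD_g^{[j]}
\]
on $M_L[[T]]$. Its inverse is $E_g(-h)$, and $E_g(h)f=(f+Thg)E_g(h)$ by \eqref{leibniz}. Since $x_lg=x_ig'$, the operator
\[
E_{g'}(-x_i)E_g(x_l)=\sum_{j\geq0}\delta_jT^j
\]
commutes with $f$. Thus $\delta_jZ\subseteq Z$ for all $j$, and $\delta_0$ is the identity. Multiplying by $E_{g'}(x_i)$ and comparing coefficients, we get
\begin{equation}\label{exchange}
x_l^jD_g^{[j]}=x_i^jD_{g'}^{[j]}+\sum_{\nu=0}^{j-1}x_i^\nu D_{g'}^{[\nu]}\delta_{j-\nu}.
\end{equation}

\emph{Step 2: the containment.} We prove $\mm^{a+c}W^{(j)}\subseteq fW$ by induction on $j$, starting with the trivial case $j=-1$. For the inductive step we must show that
\begin{equation}\label{goal}
GD_g^{[j]}Z\subseteq fW
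\end{equation}
for all monomials $g$ of degree $a$ and $G$ of degree $a+c(j+1)$. Write $G/g=x_1^{e_1}\cdots x_d^{e_d}$ with $e_i\in\ZZ$, so that $\sum_ie_i=c(j+1)$. We use a second induction, on $\sum_i\max\{-e_i,0\}$.

If this sum is zero, then $G/g\in\mm^{c(j+1)}$. For $v\in Z$, equation \eqref{leibniz} gives
\[
GD_g^{[j]}v=-f\cdot(G/g)D_g^{[j+1]}v\in fW.
\]

Otherwise $e_i<0$ for some $i$, and so $x_i$ divides $g$. The other $c$ exponents have sum greater than $c(j+1)$, so $e_l>j+1$ for some $l\neq i$. Hence
\[
g'=gx_l/x_i\qquad\text{and}\qquad G'=Gx_i^j/x_l^j
\]
are monomials. Apply \eqref{exchange} to $v\in Z$ and multiply by the monomial $G/x_l^j$. The term with index $\nu<j$ has a monomial coefficient of degree
\[
a+c(j+1)-(j-\nu)\geq a+c+c\nu.
\]
It therefore lies in $\mm^{a+c}W^{(j-1)}\subseteq fW$. Thus
\[
GD_g^{[j]}v\equiv G'D_{g'}^{[j]}v\pmod{fW}.
\]
Passing from $G/g$ to $G'/g'$ raises $e_i$ by $j+1$ and lowers $e_l$ by $j+1$, leaving it positive. So $\sum_i\max\{-e_i,0\}$ decreases, and \eqref{goal} follows.
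\end{proof}

\begin{proposition}\label{injective}
Let $M$ be expanding with a weight $w$ on $[\alpha,\beta]$. Let $s\geq\alpha$ and $N\geq1$ be integers with $s+cN+a\leq\beta$. Suppose that, for some real number $\theta>1$,
\[
w(t+a+c)\geq\theta\,w(t)\quad\text{for }s\leq t\leq s+c(N-1),\qquad\text{and}\qquad\theta^N>\dim M_{s+cN}.
\]
Then $f\colon(M_L)_s\to(M_L)_{s+a}$ is injective.
\end{proposition}

\begin{proof}
Take $W$ as in Theorem \ref{key}, and let $s\leq t\leq s+c(N-1)$. Applying expansion to the submodule generated by $W_t$, we obtain
\[
\dim W_{t+c}\geq\dim fW_{t+c}\geq\dim(S_{a+c}W_t)\geq\theta\dim W_t.
\]
Hence $\dim M_{s+cN}\geq\theta^N\dim W_s$. This forces $W_s=0$, and $W_s$ contains the kernel.
\end{proof}

\section{Koszul homology of generic forms}\label{koszul}

\subsection{Setup}\label{setup}
Let $k$ be any field and $1\leq d\leq r$. Let $f_1,\ldots,f_r$ be forms of degree $n$ in $x_1,\ldots,x_d$ whose coefficients are independent indeterminates. Let $K$ be the field generated over $k$ by these coefficients, and put
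\[
S=K[x_1,\ldots,x_d],\qquad I_n=(f_1,\ldots,f_r),\qquad H_j=H_j(f_1,\ldots,f_r;S).
\]
The $j$-th term of the Koszul complex is $S(-jn)^{\binom rj}$. As $I_n$ is $\mm$-primary, each $H_j$ has finite length, and $H_j=0$ for $j>r-d$. Self-duality of the Koszul complex and local duality give an isomorphism of graded modules
\begin{equation}\label{duality}
\operatorname{Hom}_K(H_j,K)\cong H_{r-d-j}(rn-d).
\end{equation}
Let $z_j$ be the nodes of $P_{d,r}$, and put $\tau=z_1$ and $\omega=\sqrt{n\log n}$. In this section, all implied constants depend only on $d$ and $r$.

\subsection{Main Theorem}

\begin{theorem}\label{mainthm}
There is a constant $C=C(d,r)$ such that the following hold for $n\gg0$ and $0\leq j\leq r-d$.
\begin{enumerate}[$(i)$]
\item One has $(H_j)_m=0$ if $m\leq z_jn-C\omega$ or $m\geq z_{j+1}n+C\omega$.
\item The module $H_j$ is expanding with a weight $w$ on an interval $[\alpha,\beta]$, where
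\[
\alpha=z_jn+O(\omega),\quad\beta=z_{j+1}n+O(\omega),\quad w(t)=(-1)^jn^{d-1}P_{d,r}(t/n)+O(n^{d-2}\omega).
\]
\item If $2\leq d<r$, then Conjecture \ref{froberg} holds in every degree $m$ with $|m-\tau n|\geq C\omega$.
\item For every real number $x$ that is not a node of $P_{d,r}$,
\[
\lim_{n\to\infty}\frac{\dim(H_j)_{\lfloor xn\rfloor}}{n^{d-1}}=
\begin{cases}|P_{d,r}(x)|&\text{if }z_j<x<z_{j+1},\\0&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\end{theorem}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We prove $(i)$ and $(ii)$ together, by induction on $d$ and, for fixed $d$, on $r\geq d$.

If $d=1$, an invertible change of generators turns $f_1,\ldots,f_r$ into $x_1^n,0,\ldots,0$. So $H_j$ is a sum of $\binom{r-1}{j}$ copies of $(K[x_1]/(x_1^n))(-jn)$. It is expanding with the constant weight $\binom{r-1}{j}$ on $[jn,(j+1)n-1]$, and both statements hold.

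Let $d\geq2$. Denote by $\bar H_j$ the Koszul homology of $f_1,\ldots,f_r$ on $S/(x_d)$, and by $\bar z_j$ the nodes of $P_{d-1,r}$. The restricted forms are generic, so the modules $\bar H_j$ satisfy $(i)$ and $(ii)$ for the pair $(d-1,r)$. There are exact sequences
\begin{equation}\label{section}
0\longrightarrow H_j/x_dH_j\longrightarrow\bar H_j\longrightarrow(0:_{H_{j-1}}x_d)(-1)\longrightarrow0.
\end{equation}

\emph{Step 1: vanishing in one degree.} Fix $0\leq j<r-d$ and put $z=z_{j+1}$. We find an integer $m_0\leq zn$ with $m_0=zn-O(\omega)$ and $(H_{j+1})_{m_0}=0$. If $r=d$, this step and the next are empty.

Let $F\subset K$ be the field generated over $k$ by the coefficients of $f_1,\ldots,f_{r-1}$. Let $G_i$ be the Koszul homology of these $r-1$ forms on $F[x_1,\ldots,x_d]$. The modules $G_i$ satisfy $(i)$ and $(ii)$ for the pair $(d,r-1)$, and $f_r$ is generic over $F$. We have exact sequences
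\[
(G_{j+1,K})_m\longrightarrow(H_{j+1})_m\longrightarrow(G_{j,K})_{m-n}\xrightarrow{\ f_r\ }(G_{j,K})_m.
\]
By Lemma \ref{nodes}$(ii)$, the numbers $z-1$ and $z$ both lie in $(z'_j,z'_{j+1})$. In particular, the first term vanishes for $m\leq zn$ and $n\gg0$. It therefore suffices to prove that $f_r$ is injective on $(G_{j,K})_{m_0-n}$.

Put $Q=(-1)^jP_{d,r-1}$. Since $z$ is a simple zero of $P_{d,r}$, there is $\gamma>0$ such that
\begin{equation}\label{gap}
Q(x)-Q(x-1)=(-1)^jP_{d,r}(x)\geq\gamma(z-x)
\end{equation}
for all $x\leq z$ sufficiently close to $z$. Let $\Lambda$ be a large constant, and set
\[
c=d-1,\qquad N=\lceil\Lambda\omega\rceil,\qquad m_0=\lfloor zn\rfloor-dN,\qquad s=m_0-n.
\]
Let $w$ be the weight of $G_j$. For $n\gg0$, its interval contains $[s,s+cN+n]$. If $s\leq t\leq s+c(N-1)$, then $x=(t+n)/n$ satisfies $z-o(1)\leq x\leq z-N/n$. As $Q$ is Lipschitz and bounded, part $(ii)$ for $G_j$ and \eqref{gap} give
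\[
w(t+n+c)-w(t)\geq n^{d-2}(\gamma N-C_1\omega),\qquad w(t)\leq C_2n^{d-1},
\]
where $C_1,C_2>0$ do not depend on $\Lambda$. For $\Lambda\geq2C_1/\gamma$ it follows that
\[
w(t+n+c)\geq\theta\,w(t),\qquad\text{where }\theta=1+\frac{\gamma N}{2C_2n}.
\]
Moreover, for $n\gg0$,
\[
\theta^N\geq\exp\Big(\frac{\gamma N^2}{4C_2n}\Big)\geq n^{\gamma\Lambda^2/(4C_2)}.
\]
Choose $\Lambda$ so that the last exponent is at least $d$. Since $\dim(G_j)_{s+cN}=O(n^{d-1})$, Proposition \ref{injective} applies with $a=n$. Thus $(H_{j+1})_{m_0}=0$.

\emph{Step 2: vanishing in all lower degrees.} By Lemma \ref{nodes}$(i)$ we have $z_{j+1}<\bar z_{j+2}$. Hence $(\bar H_{j+2})_m=0$ for $m\leq m_0$ and $n\gg0$. By \eqref{section}, the map $x_d\colon(H_{j+1})_{m-1}\to(H_{j+1})_m$ is injective for these $m$. Step 1 now gives $(H_{j+1})_m=0$ for all $m\leq m_0$.

\emph{Step 3: proof of $(i)$.} Step 2 proves the first vanishing in $(i)$ for $H_1,\ldots,H_{r-d}$, and it is trivial for $H_0$. By \eqref{duality}, $(H_j)_m$ is dual to $(H_{r-d-j})_{rn-d-m}$. By \eqref{identities}, $z_{r-d-j}=r-z_{j+1}$. So the second vanishing follows from the first.

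\emph{Step 4: proof of $(ii)$.} Fix $0\leq j\leq r-d$. We apply Proposition \ref{lifting} to
\[
M=H_j,\qquad A=\bar H_j,\qquad B=\bar H_{j+1}(1),
\]
with the maps from \eqref{section}. Let $u$ on $[\alpha_A,\beta_A]$ and $v$ on $[\alpha_B,\beta_B]$ be the weights of $A$ and $B$ given by induction. With $C$ as in $(i)$, put
\begin{gather*}
\alpha=\max\{\alpha_A,\lfloor z_jn-C\omega\rfloor\},\qquad b=\min\{\beta_A,\alpha_B\},\\
\beta=\min\{\beta_B,\lfloor z_{j+1}n-C\omega\rfloor-1\}.
\end{gather*}
Lemma \ref{nodes} gives $\bar z_j\leq z_j<\bar z_{j+1}<z_{j+1}\leq\bar z_{j+2}$. Hence
\[
\alpha=z_jn+O(\omega),\qquad b=\bar z_{j+1}n+O(\omega),\qquad\beta=z_{j+1}n+O(\omega),
\]
and the inequalities required in Proposition \ref{lifting} hold for $n\gg0$. Since $M/x_dM\subseteq A$, the module $M$ vanishes below degree $\alpha_A$. Together with $(i)$, this gives $M_t=0$ for $t<\alpha$. The kernel of $B_t\to(0:_Mx_d)_t$ is a quotient of $(H_{j+1})_{t+1}$, which is zero for $t\leq\beta$. Thus $M$ is expanding with the weight $w$ of Proposition \ref{lifting}.

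It remains to estimate $w$. The function $P_{d-1,r}$ is bounded and of bounded variation. Comparing sums with integrals, and using the inductive estimates for $u$ and $v$, we find
\begin{align*}
w_1(t)&=(-1)^jn^{d-1}\int_{z_j}^{t/n}P_{d-1,r}(y)\,dy+O(n^{d-2}\omega)&&(\alpha\leq t\leq b),\\
w_2(t)&=(-1)^{j+1}n^{d-1}\int_{t/n}^{z_{j+1}}P_{d-1,r}(y)\,dy+O(n^{d-2}\omega)&&(b\leq t\leq\beta).
\end{align*}
Both main terms equal $(-1)^jn^{d-1}P_{d,r}(t/n)$. Since $P_{d,r}(\bar z_{j+1})\neq0$, we get $w_1(b)/w_2(b)=1+O(\omega/n)$. This proves $(ii)$ and completes the induction.

\emph{Step 5: proof of $(iii)$ and $(iv)$.} For $d=1$, part $(iv)$ follows from the description of $H_j$ above, so let $d\geq2$. The coefficient of $T^m$ in $(1-T^n)^r/(1-T)^d$ is
\[
\chi(m)=\sum_j(-1)^j\dim(H_j)_m=n^{d-1}P_{d,r}(m/n)+O(n^{d-2}),
\]
uniformly in $m$. Together with $(i)$, this proves $(iv)$.

Now let $r>d$. We have $\chi(m)>0$ for $0\leq m<n$, and $P_{d,r}$ is positive on $[1,\tau)$ with a simple zero at $\tau$. So the first nonpositive coefficient occurs in degree $\tau n+O(1)$. By $(i)$, $\dim(S/I_n)_m$ equals $\chi(m)$ for $m\leq\tau n-C\omega$, and equals zero for $m\geq\tau n+C\omega$. This is $(iii)$.
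\end{proof}

\subsection{One more form of a different degree}

\begin{corollary}\label{extra}
Let $2\leq d\leq r$ and $0<x<y<\tau$. Put $s=\lfloor xn\rfloor$ and $t=\lfloor yn\rfloor$. For $n\gg0$, multiplication by a further generic form of degree $t-s$ gives a map $(S/I_n)_s\to(S/I_n)_t$ that is injective if $P_{d,r}(x)<P_{d,r}(y)$, and surjective if $P_{d,r}(x)>P_{d,r}(y)$.
\end{corollary}

\begin{proof}
In the first case, apply Proposition \ref{injective} to $H_0$ with the weight from Theorem \ref{mainthm}$(ii)$, taking $N=\lfloor\sqrt n\rfloor$ and a fixed $\theta$ with $1<\theta<P_{d,r}(y)/P_{d,r}(x)$. In the second case, \eqref{duality} identifies the transpose with multiplication on $H_{r-d}$ from degree $rn-d-t$ to degree $rn-d-s$. This is injective by the same argument and the symmetry in \eqref{identities}.
\end{proof}

\section{Equigenerated ideals in a standard graded domain}\label{domains}

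\subsection{Setup}
Let $R$ be a standard graded domain of dimension $d\geq2$ over an algebraically closed field $k$, with graded maximal ideal $\mm_R$ and multiplicity $e(R)$. Fix $r>d$, and define
\[
\Phi(x)=\begin{cases}P_{d,r}(x)&\text{if }0\leq x\leq\tau,\\0&\text{if }x\geq\tau,\end{cases}
\qquad\kappa=\int_0^\infty\Phi(x)\,dx=P_{d+1,r}(\tau).
\]
The dimensions of the graded pieces of Koszul homology are upper semicontinuous functions of $\mathbf f\in(R_n)^r$. We call $\mathbf f$ \emph{general} if it minimizes all of them in degrees at most $rn$. This is a nonempty open condition. Implied constants may now depend on $R$, and $\lambda$ denotes length.

\subsection{The density function of general ideals}

\begin{theorem}\label{domain}
Let $I_n\subseteq R$ be generated by $r$ general forms of degree $n$. There is a constant $C$ such that the following hold for $n\gg0$.
\begin{enumerate}[$(i)$]
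\item One has $(R/I_n)_m=0$ for $m\geq\tau n+C\omega$.
\item Uniformly in $m\geq0$,
\[
\dim_k(R/I_n)_m=e(R)n^{d-1}\Phi(m/n)+O(n^{d-2}\omega).
\]
The error is $O(n^{d-2})$ for $m\leq\tau n-C\omega$. In particular, for every $x\geq0$,
\[
\lim_{n\to\infty}\frac{\dim_k(I_n)_{\lfloor xn\rfloor}}{n^{d-1}/d!}=e(R)\big(d\,x^{d-1}-d!\,\Phi(x)\big).
\]
\item One has $\lambda(R/I_n)=\kappa\,e(R)n^d+O(n^{d-1}\log n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a Noether normalization $S=k[x_1,\ldots,x_d]\subseteq R$ by linear forms, and general forms $\mathbf g\in(S_n)^r$. Since $k$ is infinite, their Koszul homology on $S$ has the same graded dimensions as in Setup \ref{setup}.

The $S$-module $R$ is finitely generated. So Theorem \ref{mainthm}$(i)$ gives $(R/\mathbf gR)_m=0$ for $m\geq\tau n+C\omega$, after enlarging $C$. Part $(i)$ follows by semicontinuity.

Choose an exact sequence of graded $S$-modules
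\[
0\longrightarrow\bigoplus_{i=1}^{e(R)}S(-a_i)\longrightarrow R\longrightarrow N\longrightarrow0,
\]
with $a_i\geq0$ and $N$ of Krull dimension less than $d$. Let $m\leq\tau n-C\omega$. In degree $m$, the free module has no higher Koszul homology with respect to $\mathbf g$, and the terms of the Koszul complex of $N$ have dimension $O(n^{d-2})$. Hence $\dim_kH_j(\mathbf g;R)_m=O(n^{d-2})$ for $j\geq1$. The same bound holds for the generators of $I_n$, by semicontinuity. Taking Euler characteristics gives
\[
\dim_k(R/I_n)_m=\sum_j(-1)^j\binom rj\dim_kR_{m-jn}+O(n^{d-2})=e(R)n^{d-1}P_{d,r}(m/n)+O(n^{d-2}).
\]
For $m=\lfloor\tau n-C\omega\rfloor$ this is $O(n^{d-2}\omega)$. From one degree to the next, $\dim_k(R/I_n)_m$ increases by at most $\dim_k(R/x_dR)_{m+1}$. So it remains $O(n^{d-2}\omega)$ for $|m-\tau n|\leq C\omega$, as does $n^{d-1}\Phi(m/n)$. This proves $(ii)$. Summing over $m$ and using $\omega^2=n\log n$ gives $(iii)$.
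\end{proof}

\subsection{Optimal bounds for Hilbert-Kunz multiplicities}

Although Theorem \ref{domain} is asymptotic, it yields inequalities for generators of every degree.

\begin{corollary}\label{HK}
Let $I\subseteq R$ be an $\mm_R$-primary ideal generated by $r$ forms of degree $n\geq1$, so that $e(I)=e(R)n^d$.
\begin{enumerate}[$(i)$]
\item If $k$ has characteristic $p>0$, then $e_{HK}(I)\geq\kappa\,e(I)$. Moreover, as $q$ runs through the powers of $p$,
\[
\liminf_{q\to\infty}\frac{\dim_k(R/I^{[q]})_{\lfloor xq\rfloor}}{q^{d-1}}\geq e(R)n^{d-1}\Phi(x/n)\qquad\text{for all }x\geq0.
\]
\item If $R$ is a polynomial ring, of any characteristic, then $\lambda(R/I)\geq\kappa\,n^d$.
\end{enumerate}
For each fixed $R$ and $r$, the constant $\kappa$ cannot be increased in either statement.
\end{corollary}

\begin{proof}
The ideal $I^{[q]}$ is generated by $r$ forms of degree $qn$. Hence the Hilbert function of $R/I^{[q]}$ is at least that of $R/I_{qn}$, and $(i)$ follows from Theorem \ref{domain}. For $(ii)$, use the substitution $x_i\mapsto x_i^q$ instead of Frobenius. It multiplies the degree of the generators by $q$ and the colength by $q^d$.

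For optimality, take $S$ and $\mathbf g$ as in the proof of Theorem \ref{domain}. Since $S$ is regular and $R$ has rank $e(R)$ over $S$, in positive characteristic we have $e_{HK}(\mathbf gR)=e(R)\lambda(S/\mathbf gS)$. In any characteristic, $\lambda(S/\mathbf gS)/n^d$ tends to $\kappa$ by Theorem \ref{domain}$(iii)$.
\end{proof}

\section{Saturated filtrations in a standard graded domain}\label{saturated}

Let $R$ be as in Section \ref{domains}. In this section $\mathbb I=\{I_n\}$ is a \emph{filtration} of nonzero graded ideals, that is, a descending chain with $I_0=R$ and $I_mI_n\subseteq I_{m+n}$. Its density function is
\[
f_{\mathbb I}(x)=\limsup_{n\to\infty}\frac{\dim_k(I_n)_{\lfloor xn\rfloor}}{n^{d-1}/d!}.
\]
By \cite[Theorem 3.4]{DT26}, this function is locally bounded, is continuous outside one point, and satisfies
\begin{equation}\label{integral}
\int_0^xf_{\mathbb I}(y)\,dy=\lim_{n\to\infty}\frac{\sum_{m\leq xn}\dim_k(I_n)_m}{n^d/d!}.
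\end{equation}
The next result is \cite[Conjecture 1.1]{DT26}. As in the polynomial case \cite[Theorem 5.2]{DT26}, we write the density function as the integral of one in lower dimension. A very general hyperplane takes the place of generic initial ideals.

\begin{theorem}\label{sat}
Let $J\subseteq\mm_R$ be a graded ideal. The density function of $\mathbb L=\{I_n:J^\infty\}$ is continuous, and it is continuously differentiable outside at most one point.
\end{theorem}

\begin{proof}
For $d=2$ this is \cite[Theorem 6.7]{DT26}, apart from the trivial case in which all the saturations equal $R$. Let $d\geq3$ and put $L_n=I_n:J^\infty$. Extending scalars, we may assume that $k$ is uncountable.

No $R/L_n$ has $\mm_R$ as an associated prime. A very general linear form $h$ is therefore a nonzerodivisor on every $R/L_n$. By Bertini's theorem we may also assume that $\mathfrak p=(h):\mm_R^\infty$ is prime. Then $\bar R=R/\mathfrak p$ is a standard graded domain of dimension $d-1\geq2$. Each $L_n\bar R$ is nonzero, since otherwise the height one prime $\mathfrak p$, which contains $h$, would be minimal over $L_n$. Put $\bar{\mathbb L}=\{L_n\bar R\}$.

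We have $L_n\cap(h)=hL_n$, and $\mathfrak p/(h)$ has finite length. Consequently,
\[
\dim_k(L_n)_m=\sum_{i\leq m}\dim_k(L_n/hL_n)_i=\sum_{i\leq m}\dim_k(L_n\bar R)_i+O(1),
\]
uniformly in $m$ and $n$. Formula \eqref{integral} for $\bar{\mathbb L}$ now gives
\[
f_{\mathbb L}(x)=d\int_0^xf_{\bar{\mathbb L}}(y)\,dy.
\]
The integrand is locally bounded and continuous outside one point, which proves the theorem.
\end{proof}

\end{document}
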